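# Poisson–Dirichlet diffusions and a purely atomic superprocess as scaling limits of branching queues on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study particles on $\mathbb Z^d$ that split and die at rate 1 and migrate by zero-range dynamics with bounded rates. Let $\alpha$ be the maximal jump rate times the escape probability of the underlying walk. For every symmetric transient walk, the population condenses onto single sites exactly when $\alpha<1$, and the ranked occupation numbers then converge to the self-similar form of Petrov's two-parameter Poisson–Dirichlet diffusion. We also construct a spatial version of this diffusion. It is a purely atomic superprocess that solves a stochastic fast-diffusion equation, in which the generator of the motion acts on the $\alpha$-diversity. We prove that it is the scaling limit of the particle system for each fixed walk in the normal domain of attraction of an $a$-stable law, provided $d>a(1+1/\alpha)$. For the nearest-neighbour model with all rates equal to 1, $\alpha$ is Pólya's escape probability, the first limit holds for all $d\ge3$, and the second for all $d\ge5$.

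## 1. Introduction

The distributions $\mathtt{PD}(\alpha,\theta)$ of Pitman and Yor [13] are stationary for diffusions introduced by Petrov [12], which extend the infinitely-many-neutral-alleles model of Ethier and Kurtz [6]. Forman, Rizzolo, Shi and Winkel [9] lifted these to measure-valued diffusions $\mathtt{FV}(\alpha,\theta)$, by normalising and time-changing self-similar superprocesses. In those superprocesses each atom evolves as a squared Bessel process of dimension $-2\alpha$. It loses mass at a fixed rate, whatever its size, and this mass reappears in new atoms at independent locations.

For $\alpha=0$, these processes belong to a wider theory: they arise from local population models, and their spatial counterpart, super-Brownian motion, is a scaling limit of interacting lattice systems [5]. To our knowledge, neither statement has an analogue for $\alpha>0$. The known approximations [4, 12, 15, 16] have no spatial structure, and $\alpha$ is written into their rates. Explaining $\alpha$ by a population mechanism is the motivation of [4], and the role of the $\alpha$-diversity in the dynamics is a theme of [7].

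In this paper we obtain both analogues from one lattice model. The parameter $\alpha$ emerges from the geometry of the lattice, and the diversity turns out to drive the spatial motion.

### 1.1. Main results

Let $p$ be the step distribution of a symmetric, irreducible, transient random walk on $\mathbb Z^d$, with $p(0)=0$. Let $\kappa$ be the probability that the walk never returns to its starting point. Let $g$ be nondecreasing on $\{0,1,\dots\}$, with $g(0)=0<g(1)$ and $g(k)\uparrow\beta<\infty$. Set
$$\alpha:=\beta\kappa .$$
The *branching zero-range process* $(\eta_t,t\ge0)$ is the following Markov chain on finite particle configurations.

- Each particle splits in two at rate 1 and dies at rate 1.
- At rate $g(\eta(x))p(y-x)$, a particle moves from $x$ to $y$.
- At rate $\theta\ge0$, an immigrant arrives at a site with law $\nu_N$.

Here $N\to\infty$ is a scaling parameter and $\max_x\nu_N(x)\to0$. We write $|\eta|$ for the number of particles and call the particles at one site a *pile*. In the *basic model*, $p$ is the simple random walk and $g(k)=\mathbf 1\{k>0\}$, so each site is a single-server queue.

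Let $\mathcal S$ be the space of sequences $(q_1;z_1,z_2,\dots)$ with $z_1\ge z_2\ge\dots\ge0$ and $\sum z_i\le q_1$, with the product topology. Put $q_k=\sum_iz_i^k$ for $k\ge2$.

**Definition 1.1** (Ranked-mass diffusion). An $\mathtt{RM}(\alpha,\theta)$ is a continuous $\mathcal S$-valued process such that
$$q_1(t)-\theta t\qquad\text{and}\qquad q_k(t)-k(k-1-\alpha)\int_0^tq_{k-1}(s)\,ds,\quad k\ge2,$$
are martingales, the $j$th and $k$th having covariation $2jk\int_0^tq_{j+k-1}(s)\,ds$.

By Itô's formula, normalising by $q_1$ and using the clock $\int ds/q_1$ gives Petrov's diffusion. By [8, Theorem 1.1], this is the process of ranked atom sizes of $\mathtt{FV}(\alpha,\theta)$, run at half speed.

Call a sequence of configurations $\eta^N$ *separated* if $|\eta^N|=O(N)$ and $\sum_x\eta^N(x)\eta^N(x+y)=o(N^2)$ for each $y\ne0$. This excludes two macroscopic piles at bounded distance. Let $Z^N_t\in\mathcal S$ consist of the total mass and the ranked entries of $\eta_{Nt}/N$.

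**Theorem 1.2.** *Suppose the initial configurations are separated and $Z_0^N\to z\in\mathcal S$.*

1. *If $\alpha<1$, then $\mathtt{RM}(\alpha,\theta)$ from $z$ is unique in law, and $Z^N$ converges to it in distribution in Skorokhod space.*
2. *If $\alpha\ge1$ and $z_1=0$, then $\sup_{t\le T}\max_x\eta_{Nt}(x)/N\to0$ in probability for every $T$.*

**Corollary 1.3.** *Let $\alpha<1$. The ranked entries of $\eta_N/|\eta_N|$ converge in distribution*

1. *to $\mathtt{PD}(\alpha,0)$, if $\theta=0$ and one initial particle is conditioned to have descendants at time $N$;*
2. *to $\mathtt{PD}(\alpha,\theta)$, if $\theta>0$ and the system starts empty.*

For example, in the basic model on $\mathbb Z^3$, a surviving family is divided among the queues according to $\mathtt{PD}(0.6594\ldots,0)$.

We now keep track of locations, with $\theta=0$. Let $\psi$ be the characteristic exponent of a nondegenerate symmetric $a$-stable process on $\mathbb R^d$, $0<a\le2$, with generator $\mathcal A$. Formally, the limit solves
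$$\partial_t\mu=\mathcal A\,\mathscr D_\alpha(\mu)+\sqrt{2\mu}\,\dot W,\qquad
\mathscr D_\alpha(\mu)=\lim_{u\downarrow0}\Gamma(1-\alpha)u^\alpha\sum_{x:\,\mu\{x\}>u}\delta_x. \tag{1.1}$$
Replacing the diversity measure $\mathscr D_\alpha(\mu)$ by $\mu$ gives the Dawson–Watanabe equation.

To make (1.1) precise, we record the size of the atom in which each unit of mass sits, as in [3]. That is, we encode $\mu$ by $\hat\mu(dx,dz)=\mu(dx)\delta_{\mu\{x\}}(dz)$. For a finite measure $\Xi$ on $\mathbb R^d\times[0,\infty)$ and a function $f$ with $f(0)=0$, set
$$\langle\phi f\rangle=\int\phi(x)\frac{f(z)}z\,\Xi(dx,dz),$$
where $f(z)/z=f'(0)$ at $z=0$. If $\Xi=\hat\mu$ and $\mu=\sum z_i\delta_{x_i}$, this equals $\sum\phi(x_i)f(z_i)$.

Let $\mathcal F$ be the class of smooth $f$ on $[0,\infty)$ with $f(0)=0$ and bounded derivatives of every positive order. Define
$$Bf(z)=zf''(z)-\alpha\big(f'(z)-f'(0)\big),\qquad b_s(z)=s^\alpha(1-e^{-z/s}),\qquad e_\xi(x)=e^{i\xi\cdot x}.$$
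By Karamata's theorem, $\lim_{s\downarrow0}\sum_ib_s(z_i)$ is the $\alpha$-diversity of $(z_i)$. We will often use the identity
$$Bb_s=\partial_sb_s. \tag{1.2}$$

**Definition 1.4** (Spatial $\alpha$-superprocess). An $\mathtt{SP}(\alpha,\psi)$ is a continuous process $(\Xi_t,t\ge0)$ of finite measures on $\mathbb R^d\times[0,\infty)$ with two properties.

- For each $\xi$, the limit $\mathscr D_t(e_\xi):=\lim_{s\downarrow0}\int_0^t\langle e_\xi b_s\rangle_r\,dr$ exists, with locally uniform convergence in $L^1$.
- For $f\in\mathcal F$, the process
$$\langle e_\xi f\rangle_t-\int_0^t\langle e_\xi Bf\rangle_r\,dr+\psi(\xi)f'(0)\mathscr D_t(e_\xi) \tag{1.3}$$
is a martingale. Those for $(\xi,f)$ and $(\tilde\xi,\tilde f)$ have covariation $2\int_0^t\langle e_{\xi+\tilde\xi}\,zf'\tilde f'\rangle_r\,dr$.

We write $\mu_t$ for the spatial marginal of $\Xi_t$. The choice $f(z)=z$ gives the weak form of (1.1).

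**Theorem 1.5.** *For every $d\ge1$, $\alpha\in(0,1)$, exponent $\psi$ and finite measure $\mu_0$, there is an $\mathtt{SP}(\alpha,\psi)$ starting from $\hat\mu_0$. It is unique in law and strong Markov, and it has the following properties.*

1. *For each $t>0$, almost surely $\mu_t$ is purely atomic and $\Xi_t=\hat\mu_t$. The total mass and ranked atom sizes form an $\mathtt{RM}(\alpha,0)$.*
2. *The dynamics are invariant under multiplying mass and time by $c$ and space by $c^{\alpha/a}$.*
3. *If $\mu_0$ has no atoms, then $\mathbf E\mu_t(e_\xi)=E_\alpha(-\Gamma(\alpha)\psi(\xi)t^\alpha)\,\mu_0(e_\xi)$, where $E_\alpha$ is the Mittag-Leffler function.*

Given a length scale $L_N$, put
$$\Xi_t^N=\sum_x\frac{\eta_{Nt}(x)}N\,\delta_{(x/L_N,\ \eta_{Nt}(x)/N)},\qquad
D_t^N=L_N^{-a}\int_0^t\sum_xg(\eta_{Ns}(x))\,\delta_{x/L_N}\,ds .$$
Let $\hat p$ be the characteristic function of $p$. The main theorem is an invariance principle.

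**Theorem 1.6.** *Let $\theta=0$ and $\alpha<1$. Suppose that $1-\hat p(\xi)\sim\psi(\xi)$ as $\xi\to0$, and that*
$$d>a(1+1/\alpha). \tag{1.4}$$
*Then there is a function $L_N$, regularly varying with index $\alpha/a$, such that $\Xi_0^N\to\hat\mu_0$ implies $(\Xi^N,D^N)\Rightarrow(\Xi,\mathscr D)$ in Skorokhod space, where $\Xi$ is the $\mathtt{SP}(\alpha,\psi)$ from $\hat\mu_0$.*

The walk is fixed, and no parameter is assumed small. The basic model satisfies (1.4) for all $d\ge5$, and there $D^N$ counts occupied sites. In dimensions $d\le4$, the theorem covers walks with sufficiently heavy tails. We do not prove the spatial limit when $a<d\le a(1+1/\alpha)$, which includes the basic model for $d=3,4$. We also leave the slowly varying factor in $L_N$ implicit.

### 1.2. Mechanism and related work

A large pile emits particles at rate $\beta$. Each lineage performs a time-changed random walk, so a fraction $1-\kappa$ of this mass returns. The net leak is $\alpha$, however the particles obstruct each other on the way.

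The spatial limit needs more, because we must count jumps. The system has no explicit local equilibrium. Instead, we show that a lineage leaving a pile of size $N$ becomes isolated from all other particles well before it reaches the next large pile. The two distances are roughly $N^{1/(d-a)}$ and $N^{\alpha/a}$, which explains (1.4). A renewal argument then makes the number of jumps proportional to the diversity.

Condensation in conservative zero-range processes is caused by decreasing rates [10], whereas here it is caused by branching. The inclusion process on the complete graph converges to the Poisson–Dirichlet diffusion with $\alpha=0$ [3]. The escape probability appears as a branching rate in the voter model limit [5]; here it appears in the scaling exponents. The mean in Theorem 1.5(3) is that of the fractional kinetics process known from trap models [2]. Volterra equations with the kernel of Section 4 describe local times of stable processes [17].

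### 1.3. Organization of the paper

Section 2 identifies the leak rate. Section 3 proves Theorem 1.2 and Corollary 1.3. Section 4 treats uniqueness and properties of $\mathtt{SP}(\alpha,\psi)$. Section 5 studies a tagged lineage, and Section 6 completes the proofs of Theorems 1.5 and 1.6.

## 2. Preliminaries on branching zero-range processes

Let $\mathcal L$ be the generator and $p_j$ the $j$-step distribution. Write $\Delta u=p*u-u$, $g_x=g(\eta(x))$, $z_x=\eta(x)/N$ and $q=|\eta|/N$. In convolutions and under $\Delta$, the symbol $g$ stands for $x\mapsto g_x$. Thus $\mathcal L\eta(x)=\Delta g(x)+\theta\nu_N(x)$.

Let $h=\kappa\sum_{k\ge0}p_k$ be the probability of hitting the origin, and let $h_j=p_j*h$. Then
$$\Delta h_j=-\kappa p_j,\qquad \|h_j\|_\infty\to0,\qquad h(x+y)\ge h(x)h(y). \tag{2.1}$$

The number of particles is a critical birth–death chain with immigration. So if $|\eta_0|=O(N)$, all moments of $\sup_{t\le T}q(\eta_{Nt})$ are bounded in $N$. In Sections 2 and 3, integrands in $ds$ are evaluated at $\eta_{Ns}$. A process is *negligible* if its supremum norm on each $[0,T]$ tends to $0$ in $L^1$.

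### 2.1. Large piles stay apart

**Lemma 2.1.**

1. *Let $\theta=0$. For each $\delta>0$ there is $C_\delta$ with $\mathbf E_\eta\eta_t(x)\le\eta(x)+C_\delta+\delta t$ for all $\eta,x,t$.*
2. *Let $R_y=\sum_xz_xz_{x+y}$, $y\ne0$. For separated initial states, $\sup_{t\le T}\mathbf ER_y(\eta_{Nt})\to0$.*

*Proof.* Put $\varepsilon=\delta/(2+\beta)$ and choose $m$ with $\beta-g(m)\le\varepsilon$. Define $F(0)=0$ and
$$F(k+1)-F(k)=c_k:=\min\Big\{1,\ \varepsilon\sum_{m<j\le k}1/j\Big\}.$$
Then $F(k)\le k\le F(k)+C_\delta$. With $k=\eta(x)$,
$$\mathcal LF(\eta(x))\le(k+\beta)(c_k-c_{k-1})+(\beta-g(k))c_{k-1}+\theta\nu_N(x)\le\delta+\theta\nu_N(x).$$
This gives (1). No transition moves two sites in the same direction, so
$$\mathcal L\sum_xF(\eta(x))F(\eta(x+y))\le2(\delta+\theta\|\nu_N\|_\infty)|\eta|.$$
The sum on the left differs from $N^2R_y$ by at most $2C_\delta|\eta|$. Letting $N\to\infty$ and then $\delta\to0$ gives (2). $\square$

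For a bounded symmetric $K$, let $P_K=\sum_{x,y}K(x-y)\eta(x)(\eta(y)-\mathbf 1_{x=y})$. Direct computation gives
$$\mathcal LP_K=2K(0)|\eta|+2\sum_{x,y}\Delta K(x-y)\,g_x\,(\eta(y)-\mathbf 1_{x=y})+2\theta\sum_y(K*\nu_N)(y)\eta(y). \tag{2.2}$$
Take $K=h_j$. Since $P_K\ge0$ and $\kappa p_j(0)\le h_j(0)$, we obtain, for $|\eta_0|=O(N)$,
$$\mathbf E\int_0^T\sum_xz_x\,(p_j*g)(x)\,ds\le C\|h_j\|_\infty. \tag{2.3}$$

### 2.2. The leak rate of a large pile

**Proposition 2.2.** *Let the initial states be separated. Let $u$ be smooth and bounded, with bounded derivatives, and vanish near $0$. For any $\phi=\phi_N$ with $|\phi|\le1$, the process*
$$\int_0^t\sum_x\phi(x)u(z_x)\big(\Delta g(x)+\alpha\big)\,ds$$
*is negligible.*

*Proof.* The integrand is $O(q)$, so it suffices to treat fixed $t$. For $y\ne0$, let $U_y=\sum_x\phi(x)u(z_x)z_{x+y}$, so $|U_y|\le CR_y$. We have $N\mathcal Lu(z_x)=O(z_x)$, and only $O(q)$ sites $x$ contribute. Therefore
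$$N\mathcal LU_y=\sum_x\phi(x)u(z_x)\Delta g(x+y)+O(R_y)+o(1)q .$$
The martingale part of $U_y(\eta_{Nt})$ has quadratic variation rate $O((1+q)R_y)$ from branching, and $O((1+q)^3/N)$ from the other transitions. By Lemma 2.1(2) and the moment bounds on $q$,
$$\int_0^t\sum_x\phi(x)u(z_x)\Delta g(x+y)\,ds\to0\quad\text{in }L^1. \tag{2.4}$$

The function $k_j=h-h_j$ is summable and $\Delta k_j=\kappa(p_j-p_0)$. Hence
$$k_j(0)\Delta g(x)+\kappa g_x=\kappa(p_j*g)(x)-\sum_{y\ne0}k_j(y)\Delta g(x+y).$$
Multiply by $\phi(x)u(z_x)$, sum over $x$ and integrate. Where $u(z_x)\neq0$, we have $\kappa g_x\to\alpha$ uniformly. The right side is controlled by (2.3) and (2.4). Finally let $j\to\infty$, so that $k_j(0)\to1$. $\square$

## 3. Ranked masses

### 3.1. Semimartingale decomposition

Let $\phi(x)=e^{i\zeta\cdot x}$ with $\zeta=\zeta_N\to0$, and write $\langle\phi f\rangle_t^N=\sum_x\phi(x)f(\eta_{Nt}(x)/N)$.

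**Proposition 3.1.** *Let the initial states be separated and let $f\in\mathcal F$ be linear near $0$. Up to a negligible process,*
$$\langle\phi f\rangle_t^N-\int_0^t\langle\phi Bf\rangle_s^N\,ds+f'(0)\int_0^t\Big((1-\hat p(\zeta))\sum_x\phi(x)g_x-\theta\nu_N(\phi)\Big)ds$$
*is a martingale with jumps $O(1/N)$. Up to a negligible process, two such martingales have covariation $2\int_0^t\langle\phi\tilde\phi\,zf'\tilde f'\rangle^N_s\,ds$.*

*Proof.* For $f(z)=z$ the drift is exact. If $f$ vanishes near $0$, Taylor's formula gives
$$N\mathcal L\sum_x\phi(x)f(z_x)=\sum_x\phi(x)\big(z_xf''(z_x)+f'(z_x)\Delta g(x)\big)+o(1)q,$$
and Proposition 2.2 applies with $u=f'$.

Branching produces the stated covariation. Migration contributes at rate $O(q/N)$ if one of the two functions vanishes near $0$. If both are linear, it contributes at rate $o(1)q$, because $\zeta,\tilde\zeta\to0$. Immigration contributes at rate $O(1/N)$. $\square$

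### 3.2. Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* Take $\phi=1$. The functions in Proposition 3.1 separate the points of $\mathcal S$, and the sets $\{q_1\le K\}$ are compact. So $Z^N$ is tight with continuous limits, and every limit satisfies the corresponding martingale identities.

If $f(0)=f'(0)=0$, cut $f$ off smoothly at scale $\delta$ near the origin. The resulting $f_\delta$ vanishes near $0$ and satisfies
$$|f-f_\delta|+|B(f-f_\delta)|\le Cz\mathbf 1\{z\le2\delta\},\qquad|f'-f_\delta'|\le C\delta. \tag{3.1}$$
Apply this to $f(z)=z^k$, $k\ge2$, also truncating at infinity. We obtain all the identities of Definition 1.1, except that the drift of $q_2$ is $2(1-\alpha)\sum_iz_i$ rather than $2(1-\alpha)q_1$. If $\alpha\ge1$, then $q_2$ is a nonnegative supermartingale, which proves (2).

Let $\alpha<1$. By (2.2), $\mathcal LP_{k_j}\ge2(k_j(0)-\alpha)|\eta|$. By Lemma 2.1(2), $N^{-2}P_{k_j}-k_j(0)\sum_xz_x^2\to0$ in $L^1$ at fixed times. Letting $N\to\infty$ and then $j\to\infty$ gives
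$$\mathbf Eq_2(t)-q_2(0)\ge2(1-\alpha)\int_0^t\mathbf Eq_1(s)\,ds.$$
Comparing with the drift found above, we see that $\sum_iz_i=q_1$ for almost every time, almost surely. So every limit is an $\mathtt{RM}(\alpha,\theta)$.

For uniqueness, give $q_k$ degree $k$. The generator $\mathcal G$ lowers the degree of a homogeneous polynomial in $(q_k)$ by one. Conditional moments are therefore given by the finite series $e^{t\mathcal G}$. They determine the conditional law, since $q_1$ has an exponential moment and $q_k\le q_1^k$. $\square$

*Proof of Corollary 1.3.* Let $P$ be a monomial of degree $n\geq1$, and let $\pi$ denote expectation under $\mathtt{PD}(\alpha,\theta)$, with $q_1=1$. Petrov's generator maps $P$ to $\mathcal GP-n(n-1+\theta)P$. Stationarity [12] thus gives
$$\pi(\mathcal GP)=n(n-1+\theta)\,\pi(P).$$

For (2), the time-1 moment of $\mathtt{RM}(\alpha,\theta)$ from $0$ is
$$\mathcal G^nP/n!=\theta(\theta+1)\cdots(\theta+n-1)\,\pi(P).$$
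These are the moments of a $\mathtt{PD}(\alpha,\theta)$ sequence multiplied by an independent Gamma variable.

For (1), start from $\lfloor cN\rfloor$ particles. Place them so far apart that, with probability tending to 1, their families do not meet by time $N$. The limit starts from $(c;0,0,\dots)$. Its time-1 moment is a polynomial in $c$ with linear coefficient
$$\frac{\mathcal G^{n-1}P}{(n-1)!\,q_1}=n!\,\pi(P).$$
The $q_k$ are additive over independent families, and hence so are their joint cumulants. The cumulants of one family are therefore $O(1/N)$, and they differ from its moments by $O(N^{-2})$. It follows that $N\,\mathbf E_{\delta_0}P(Z_1^N)\to n!\,\pi(P)$.

The survival probability is $1/(1+N)$. So the conditional moments converge to those of a $\mathtt{PD}(\alpha,0)$ sequence multiplied by an independent exponential variable. $\square$

From now on, $\alpha<1$ and $\theta=0$. Put
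$$\bar b_\varepsilon=\int_0^\infty e^{-s}b_{s+\varepsilon}\,ds,\qquad\bar b=\bar b_0 .$$
Then $\bar b_\varepsilon(z)/z\to\bar b(z)/z$ uniformly as $\varepsilon\downarrow0$.

**Corollary 3.2.** *For separated initial states,*
$$\lim_{\delta\downarrow0}\limsup_N\mathbf E\int_0^T\sum_xz_x\mathbf 1\{z_x\le\delta\}\,ds=0, \tag{3.2}$$
*and Proposition 3.1 holds for all $f\in\mathcal F$. Moreover, for $\varepsilon>0$,*
$$\mathbf E\int_0^\infty e^{-s}\Big(\langle\phi b_\varepsilon\rangle_s^N+\bar b_\varepsilon'(0)(1-\hat p(\zeta))\sum_x\phi(x)g_x\Big)ds=\langle\phi\bar b_\varepsilon\rangle_0^N+o(1). \tag{3.3}$$

*Proof.* Equation (3.2) restates that $\sum z_i=q_1$ in every limit. Together with (3.1), it extends Proposition 3.1, by letting $\delta\to0$ slowly with $N$.

By (1.2), $B\bar b_\varepsilon-\bar b_\varepsilon=-b_\varepsilon$. Integrating against $e^{-s}$ gives (3.3). The infinite horizon causes no difficulty: the formula for the linear part of $\bar b_\varepsilon$ is exact, and all other terms are $O(q)$. $\square$

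## 4. The spatial $\alpha$-superprocess

### 4.1. Uniqueness

**Proposition 4.1.** *An $\mathtt{SP}(\alpha,\psi)$ is determined in law by its initial state, and it is strong Markov.*

*Proof.* Fix $\xi$. Let $f_t^\circ$ be either $b_{s+t}$ for some $s>0$, or the function $z$. In both cases $\partial_tf_t^\circ=Bf_t^\circ$. Let $K$ be the continuous solution of the linear Volterra equation
$$K(t)=\psi(\xi)\Big((f_t^\circ)'(0)-\int_0^tK(v)(t-v)^{\alpha-1}dv\Big),$$
and define
$$f_t^\varepsilon=f_t^\circ-\int_0^tK(v)\,b_{t-v+\varepsilon}\,dv,\qquad f_t=f_t^0 .$$
Then $K(t)=\psi(\xi)f_t'(0)$ and $(B-\partial_t)f_t^\varepsilon=K(t)b_\varepsilon$. Also $(f_t^\varepsilon)'\to f_t'$ uniformly for bounded $t$.

By (1.3), the finite-variation part of $r\mapsto\langle e_\xi f^\varepsilon_{t-r}\rangle_r$ has differential
$$K(t-r)\langle e_\xi b_\varepsilon\rangle_r\,dr-\psi(\xi)(f_{t-r}^\varepsilon)'(0)\,\mathscr D(dr,e_\xi).$$
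Its integral tends to $0$ with $\varepsilon$, by the definition of $\mathscr D$. The martingale parts converge in $L^2$. Hence
$$M_r=\langle e_\xi f_{t-r}\rangle_r,\qquad0\le r\le t, \tag{4.1}$$
is a martingale, and two such martingales have covariation rate $2\int e_{\xi+\tilde\xi}\,f'_{t-r}\tilde f'_{t-r}\,d\Xi_r$.

Apply Itô's formula to a product of $n$ of these martingales. It expresses $\mathbf E\prod_{j\le n}\langle e_{\xi_j}b_{s_j}\rangle_t$ in terms of $\Xi_0$ and the moment measures $\mathbf E\,\Xi_r^{\otimes(n-1)}$, $r\le t$. The functions $e_\xi(x)b_s(z)/z$ determine finite measures. By induction, all moment measures of $\Xi_t$ are determined.

The total mass is a Feller diffusion and has an exponential moment, so these moments determine the law of $\Xi_t$. The same argument applies conditionally on the past at any bounded stopping time, which proves both claims. $\square$

### 4.2. Atoms

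For $f_t^\circ(z)=z$, the Volterra equation gives
$$f_t'(0)=E_\alpha(-\Gamma(\alpha)\psi(\xi)t^\alpha). \tag{4.2}$$
This lies in $[0,1]$, since $x\mapsto E_\alpha(-x)$ is completely monotone [14]. Hence $K\ge0$ and $0\le f_t'\le1$.

**Proposition 4.2.** *Let $\Xi$ be an $\mathtt{SP}(\alpha,\psi)$ from $\hat\mu_0$. Suppose that on $\{z>0\}$ each $\Xi_t$ has the form $\sum_iz_i\delta_{(x_i,z_i)}$. Then for each $t>0$, almost surely $\Xi_t\{z=0\}=0$ and the $x_i$ are distinct.*

*Proof.* By (4.1) with $\xi=0$,
$$s^{\alpha-1}\,\mathbf E\,\Xi_t\{z=0\}\le\mathbf E\langle b_s\rangle_t=\langle b_{s+t}\rangle_0\le t^{\alpha-1}\mu_0(\mathbb R^d).$$
Letting $s\downarrow0$ proves the first claim.

For the second, take $f_t^\circ(z)=z$. By (4.1),
$$\mathbf E|\mu_t(e_\xi)|^2=|\langle e_\xi f_t\rangle_0|^2+2\mathbf E\int_0^t\langle z(f_{t-r}')^2\rangle_r\,dr .$$
Next apply (1.3) at frequency $0$ to $(f^\varepsilon_{t-r})^2$. Truncation justifies this, because every $z_i$ is at most the total mass. Using
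$$B(f^2)=2z(f')^2+2f\,\big(Bf-\alpha f'(0)\big)$$
and $b_\varepsilon\le\varepsilon^\alpha$, let $\varepsilon\downarrow0$ and subtract. This yields
$$\mathbf E|\mu_t(e_\xi)|^2-\mathbf E\sum_iz_i(t)^2=|\langle e_\xi f_t\rangle_0|^2-\langle f_t^2\rangle_0+2\alpha\int_0^tf'_{t-r}(0)\,\mathbf E\langle f_{t-r}\rangle_r\,dr. \tag{4.3}$$

Let $|\xi|\to\infty$. By (4.2), $f_r'(0)\to0$ for $r>0$. So the integral vanishes, as does the contribution of the non-atomic part of $\mu_0$. The Laplace transform of $K$ converges to $\lambda^{\alpha-1}/\Gamma(\alpha)$, so $f_t$ converges pointwise.

Now average (4.3) over $\xi$ in large cubes. By Wiener's lemma, the average of the right side tends to $0$, and that of the left side tends to $\mathbf E\sum_x\mu_t\{x\}^2-\mathbf E\sum_iz_i(t)^2$. Hence no two $x_i$ coincide. $\square$

## 5. A tagged lineage

We now assume the hypotheses of Theorem 1.6. Fourier inversion gives $\|p_k\|_\infty\le Ck^{-d/a}$. Since $\|p_k\|_{1+\gamma}\le\|p_k\|_\infty^{\gamma/(1+\gamma)}$, we have
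$$H:=\sum_xh(x)^{1+\gamma}<\infty\qquad\text{for }\ \frac a{d-a}<\gamma<\alpha. \tag{5.1}$$
This range is nonempty by (1.4). Fix $\gamma$ in it.

### 5.1. The potential at occupied sites

The *potential* of $\eta$ is $Y=h*\eta$. By (2.1),
$$Y(x)\ge h(x-y)Y(y),\qquad Y(y)\ge\eta(y). \tag{5.2}$$
For $\chi:\mathbb Z^d\to[0,1]$ and $F(\eta,x)\ge0$, put
$$I_\chi(F)=\mathbf E_\eta\int_0^\infty e^{-t/N}\sum_x\chi(x)F(\eta_t,x)\,dt .$$
Let $I_\chi^*(F)$ be the supremum of this quantity over translates of $\chi$.

Given $\delta\in(0,1)$ and $R$, call a site $y$ *good* if $Y(w)\le\delta/2$ for some $w$ with $|w-y|_\infty\le2R$. Otherwise call it *bad*.

**Proposition 5.1.** *The following hold for all large $N$, uniformly in $\eta$ and $\chi$.*

1. *$I_\chi^*(gY^\gamma)\le C\big(|\eta|^{1+\gamma}+I_\chi^*(g)\big)$.*
2. *For $\delta,\varepsilon>0$ there is $R$ such that, whenever $\chi=1$ on $\Lambda+[-R,R]^d$,*
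$$I_{\mathbf 1_\Lambda}(g\mathbf 1_{\rm bad})\le\varepsilon\big(|\eta|^{1+\gamma}+I_\chi^*(g)\big).$$

The proof uses the fact that a large pile keeps nearby sites busy. Put $w_{xy}=\eta(y)h(x-y)Y(x)^{\gamma-1}$, so that $\sum_yw_{xy}=Y(x)^\gamma$.

**Lemma 5.2.** *For every finite $S\subset\mathbb Z^d$ and $\varepsilon>0$, there are $t_0$ and $m$ such that, if $x-y\in S$ and $\eta(y)\ge m$,*
$$\frac1{t_0}\int_0^{t_0}\mathbf E_\eta\big[(g_xw_{xy})(\eta_t)\big]dt\ge(1-\varepsilon)\beta\,h(x-y)\,w_{xy}(\eta).$$

*Proof.* Let $u(x)=t_0^{-1}\int_0^{t_0}\mathbf E_\eta g(\eta_t(x))\,dt$. By Lemma 2.1(1), for any $\delta'>0$ we can choose $t_0$, independently of $\eta$, so that $\Delta u\le\delta'$ everywhere. Optional stopping gives
$$u(x)\ge u(y)\,\mathbf P_x\{\text{the walk hits }y\text{ within }k\text{ steps}\}-k\delta'.$$
Choose $k$ large, then $\delta'$ small, and fix $t_0$.

Both $\eta_t(y)$ and $Y_t(x)$ have bounded drift, and each has quadratic variation rate at most a constant times one plus its value. Both start above $m\min_Sh$. So, as $m\to\infty$, their relative changes on $[0,t_0]$ tend to $0$ in probability, uniformly in $\eta$. Thus $u(y)\to\beta$, and $w_{xy}(\eta_t)/w_{xy}(\eta)\to1$ in probability. Since $g$ is bounded and $w_{xy}\ge0$, the claim follows. $\square$

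*Proof of Proposition 5.1.* (1) We bound $\mathcal LY(x)^{1+\gamma}$. For $A\geq0$ and $A+v\ge0$,
$$\big|(A+v)^{1+\gamma}-A^{1+\gamma}-(1+\gamma)A^\gamma v\big|\le|v|^{1+\gamma}.$$
So, by (2.1), migration contributes at most
$$-(1+\gamma)\kappa\,g_xY(x)^\gamma+\sum_yg_y\,\big(h^{1+\gamma}+p*h^{1+\gamma}\big)(x-y).$$
Branching at a site $y$ with $\eta(y)<m$ contributes at most $2\eta(y)h(x-y)^{1+\gamma}$. If $\eta(y)\ge m$, then $h(x-y)\le Y(x)/m$, and Taylor's formula bounds the contribution by
$$\frac{(1+\gamma)\gamma}{1-1/m}\,h(x-y)\,w_{xy}. \tag{5.3}$$

For $x-y\notin S$, we use (5.2) to get $h(x-y)w_{xy}\le h(x-y)^{1+\gamma}Y(y)^\gamma$. For $x-y\in S$, Lemma 5.2 and the Markov property give
$$I_\chi\Big(\sum_{y:\,x-y\in S,\ \eta(y)\ge m}h(x-y)w_{xy}\Big)\le\frac{e^{t_0/N}}{(1-\varepsilon)\beta}\,I_\chi(gY^\gamma).$$

Apply Dynkin's formula to $e^{-t/N}\sum_x\chi(x)Y(x)^{1+\gamma}$. By Minkowski's inequality, its initial value is at most $H|\eta|^{1+\gamma}$. Taking the supremum over translates of $\chi$, we obtain
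$$\kappa I^*_\chi(gY^\gamma)\le H|\eta|^{1+\gamma}+C_mI_\chi^*(g)+\frac\gamma{1-1/m}\Big[\frac{e^{t_0/N}}{(1-\varepsilon)\beta}+\frac1{g(1)}\sum_{x\notin S}h(x)^{1+\gamma}\Big]I_\chi^*(gY^\gamma).$$
All terms are finite, since $\sum_xg_xY(x)^\gamma\le\beta|\eta|^{1+\gamma}$. Because $\gamma/\beta<\kappa$, we can choose $S$, $\varepsilon$ and $m$ so that the last coefficient stays strictly below $\kappa$ for large $N$. This proves (1).

(2) Repeat the computation with $Y_j=h_j*\eta=p_j*Y$. The negative term becomes $-(1+\gamma)\kappa(p_j*g)(x)Y_j(x)^\gamma$. Since $Y_j(x)\ge h_j(x-y)\eta(y)$, branching at $y$ contributes at most $Ch_j(x-y)^{1+\gamma}\eta(y)^\gamma$. Part (1) therefore gives
$$I_\chi\big((p_j*g)Y_j^\gamma\big)\le C\sum_xh_j(x)^{1+\gamma}\,\big(|\eta|^{1+\gamma}+I_\chi^*(g)\big).$$
The sum over $x$ tends to $0$ as $j\to\infty$, by dominated convergence.

Choose $R$ with $p_j([-R,R]^d)\ge1/2$. If $y$ is bad, then $Y_j\ge\delta/4$ on $y+[-R,R]^d$. So the left side is at least $\frac12(\delta/4)^\gamma I_{\mathbf 1_\Lambda}(g\mathbf 1_{\rm bad})$. $\square$

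### 5.2. Isolation

We use the standard size-biased tree with a spine [11]. Let the particle that leaves a pile be chosen uniformly. Under $\hat{\mathbf P}_{\eta,x}$, one particle at $x$ is tagged. It never dies, and it gives birth to untagged particles at rate 2. All other rules are unchanged.

Let $X_t$ be the position of the tagged particle. We call its jumps *steps*. They occur at rate $g(\eta(X))/\eta(X)$, and the successive positions follow the $p$-walk. A step is *good* or *bad* according to the status of the departure site just before it.

Let $\mathbf e$ be an independent exponential time with mean $N$. Let $t_1<t_2<\cdots$ be the step times, and $\ell$ the number of steps before $\mathbf e$. The many-to-one formula gives
$$I_\chi(\eta F)=\sum_x\eta(x)\,\hat{\mathbf E}_{\eta,x}\int_0^{\mathbf e}(\chi F)(\eta_t,X_t)\,dt,\qquad
I_\chi(gF)=\sum_x\eta(x)\,\hat{\mathbf E}_{\eta,x}\sum_{k\le\ell}(\chi F)(\eta_{t_k-},X_{t_k-}). \tag{5.4}$$
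In particular, if $\chi$ is the indicator of a cube of radius $r\geq1$, then
$$I_\chi^*(g)\le|\eta|\Big(1+\sum_{k\geq1}\min\{1,Cr^dk^{-d/a}\}\Big)\le C|\eta|\,r^a. \tag{5.5}$$

Write $\mathbf Q=\hat{\mathbf P}_{\delta_0,0}$. A step is *isolating* if $Y(X)\le1+\delta$ just after it.

**Lemma 5.3.** *If $Y(x)\le1+\delta$, then the law of $(X_t-x,\eta_t(X_t))_{t\ge0}$ under $\hat{\mathbf P}_{\eta,x}$ is within total variation distance $\delta$ of its law under $\mathbf Q$.*

*Proof.* Call the tagged particle and its future descendants young, and all other particles old. Write $\eta=\eta'+\eta''$ accordingly. At sites other than $X$, use the basic coupling [1]: young particles leave at rate $g(\eta')$, and old ones at rate $g(\eta)-g(\eta')$.

Until an old particle shares a site with $X$, the young system evolves as under $\mathbf Q$. Up to that time, $\sum_yh(y-X)\eta''(y)$ is a nonnegative local martingale, because $h$ is harmonic off the origin and $p$ is symmetric. It starts at most at $\delta$, and it is at least 1 at a meeting. So a meeting has probability at most $\delta$. $\square$

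**Lemma 5.4.** *Fix $\delta$ and $R$. Uniformly in the initial state, the probability that the first $m$ steps include at least $m/2$ good steps but no isolating step tends to $0$ as $m\to\infty$.*

*Proof.* It suffices to find $J$ and $c>0$ such that, given the state just before a good step, one of the next $J$ steps is isolating with probability at least $c$. Indeed, $m/2$ good steps provide at least $m/(2J)-2$ disjoint such attempts.

Let $w$ be as in the definition of a good site. Choose a path to $w$ with positive $p$-probability, from a fixed finite collection of paths up to translation. Prescribe that the tagged particle follows this path at given times within one time unit, without giving birth.

The potential at $w$ of the other particles is then a nonnegative supermartingale starting at most at $\delta/2$. With probability at least $1/2$ it stays at most $\delta$. On this event, (5.2) bounds all piles along the path, so the step rate is bounded above and below. The likelihood of the prescribed behaviour is therefore bounded below. Integrating over the step times gives $c$. $\square$

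**Lemma 5.5.** *Fix $\delta$, and suppose that $|\eta|=O(N)$ and $\eta(x)\ge\delta N$. Let $\Lambda$ be the cube of radius $r=N^{\gamma/a}$ centred at $x$. The $\hat{\mathbf P}_{\eta,x}$-probability that $X$ leaves $\Lambda$ before $\mathbf e$ without an earlier isolating step tends to $0$.*

*Proof.* Let $m=\lfloor cr^a\rfloor$. For small $c$, the walk is unlikely to leave $\Lambda$ within $m$ steps. By Proposition 5.1(2), (5.4) and (5.5), the expected number of bad steps from $\Lambda$ before $\mathbf e$ is at most $C\varepsilon r^a/\delta$. For small $\varepsilon$, this number is unlikely to exceed $m/2$. Lemma 5.4 handles the remaining event. $\square$

### 5.3. The number of steps

Let $\bar{\mathbf E}_\eta$ denote expectation when the tagged particle is chosen uniformly from $\eta$. Define
$$v_N=\mathbf E_{\mathbf Q}\,\ell,\qquad L_N^a=\frac1{N\bar b(1)}\,\mathbf E_{\lfloor N\rfloor\delta_0}\int_0^\infty e^{-t/N}\sum_xg(\eta_t(x))\,dt. \tag{5.6}$$

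**Proposition 5.6.**

1. *For all large $N$ and all $\eta\neq0$, we have $\bar{\mathbf E}_\eta\ell\le8v_N+C|\eta|^\gamma$.*
2. *$L_N^a/N^\gamma\to\infty$ and $L_N^a\le Cv_N$.*
3. *If $|\eta^N|=O(N)$, then $\ell/v_N$ is uniformly integrable under $\bar{\mathbf E}_{\eta^N}$ as $N\to\infty$.*

*Proof.* Fix $\delta$. By Proposition 5.1(2) with $\chi=1$, choose $R$ so that the expected number of bad steps before $\mathbf e$ is at most $\delta(|\eta|^\gamma+\bar{\mathbf E}\ell)$. Choose $m$ so that the probability in Lemma 5.4 is at most $\delta$.

Let $u\ge1$ be an integer. On $\{\ell>k+m+u\}$, the steps $k+1,\dots,k+m$ fall into one of three cases.

- More than half are bad. Summed over $k\ge0$, these probabilities total at most twice the expected number of bad steps.
- At least half are good and none is isolating. This has probability at most $\delta\,\bar{\mathbf P}\{\ell\ge k\}$.
- One is isolating, and more than $u$ steps follow it. By Lemma 5.3, the memorylessness of $\mathbf e$ and Markov's inequality, this has probability at most $(v_N/u+\delta)\,\bar{\mathbf P}\{\ell>k\}$.

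Summing over $k$ gives
$$\bar{\mathbf E}(\ell-m-u)^+\le(v_N/u+4\delta)\,\bar{\mathbf E}\ell+3\delta|\eta|^\gamma. \tag{5.7}$$
Taking $\delta=1/16$ and $u=\lceil4v_N\rceil$ proves (1).

For (2), start from $\lfloor N\rfloor\delta_0$. Since $b_\varepsilon(z)\le\varepsilon^{\alpha-\gamma}z^\gamma$, equation (3.3) with $\zeta=0$ and Proposition 5.1(1) give
$$\bar b_\varepsilon(1)+o(1)\le C\varepsilon^{\alpha-\gamma}\big(1+L_N^a/N^\gamma\big).$$
As $\varepsilon$ is arbitrary, $L_N^a/N^\gamma\to\infty$. Then (1) gives $L_N^a\le Cv_N$.

For (3), divide (5.7) by $v_N$, take $u$ to be a large multiple of $v_N$, and use (1) and (2). $\square$

## 6. The invariance principle

### 6.1. The expected number of jumps

Put $\phi(x)=e^{i\xi\cdot x/L_N}$, and define
$$W_N^\xi(\eta)=\mathbf E_\eta\int_0^\infty e^{-t}D^N(dt,e_\xi),\qquad\Theta_N(\xi)=W_N^\xi(\lfloor N\rfloor\delta_0)/\bar b(1).$$
By (5.6), $\Theta_N(0)=1$. Call a sequence $\eta^N$ *dust-free* if $\lim_{\delta\downarrow0}\limsup_N\sum_xz_x\mathbf 1\{z_x\le\delta\}=0$.

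The next result says that piles contribute additively to the expected number of jumps, each through an explicit function of its size.

**Proposition 6.1.** *We have $L_N^a\asymp v_N$ and $\lim_{\xi\to0}\limsup_N\sup_{|\xi'|\le|\xi|}|\Theta_N(\xi')-1|=0$. If $\eta^N$ is separated and dust-free, and $\xi=\xi_N$ is bounded, then*
$$W_N^\xi(\eta^N)=\Theta_N(\xi)\,\langle\phi\bar b\rangle_0^N+o(1). \tag{6.1}$$

*Proof.* Fix $\varepsilon>0$ and $\gamma'\in(\gamma,\alpha)$. With $Z_t=\eta_t(X_t)/N$, consider the functionals
$$A_1=\frac1{v_N}\sum_{k\le\ell}\phi(X_{t_k-}),\qquad A_2=\frac1N\int_0^{\mathbf e}\phi(X_t)\frac{b_\varepsilon(Z_t)}{Z_t}\,dt .$$
Let $u_j=\mathbf E_{\mathbf Q}A_j$ and $U_j=N^{-1}\sum_x\eta^N(x)\,\hat{\mathbf E}_{\eta^N,x}A_j$. By (5.4),
$$U_1=\frac{L_N^a}{v_N}W_N^\xi(\eta^N),\qquad U_2=\mathbf E\int_0^\infty e^{-t}\langle\phi b_\varepsilon\rangle_t^N\,dt .$$
The bounds $|A_1|\le\ell/v_N$ and $|A_2|\le\varepsilon^{\alpha-1}\mathbf e/N$ are uniformly integrable, by Proposition 5.6(3). This also holds under $\mathbf Q$.

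*Step 1: restarting at isolation.* Suppose the tagged particle starts in a pile of size at least $\delta N$. Let $\sigma$ be the time of its first isolating step, provided this precedes both $\mathbf e$ and its exit from the cube of Lemma 5.5. In all other cases set $\sigma=\infty$.

Particles starting in smaller piles, and those that exit before $\sigma\wedge\mathbf e$, have vanishing total weight as $N\to\infty$ and then $\delta\to0$. This follows from the dust-free assumption and Lemma 5.5. Let $\delta=\delta_N\to0$ slowly enough to preserve this. By uniform integrability, these particles contribute $o(1)$ to $U_1$ and $U_2$.

Next consider the contributions made inside the cubes before $\sigma$. There are $O(1/\delta)$ cubes. By (5.5), the indicator $\chi$ of their union satisfies $I_\chi^*(g)\le CN^{1+\gamma}/\delta$. The contribution to $U_1$ is therefore $o(1)$, by Proposition 5.6(2). By Proposition 5.1(1) with exponent $\gamma'$, the contribution to $U_2$ is at most
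$$C\varepsilon^{\alpha-\gamma'}N^{-1-\gamma'}I_\chi(gY^{\gamma'})\le C\varepsilon^{\alpha-\gamma'}.$$

After $\sigma$, we apply Lemma 5.3 and uniform integrability. Also $\phi(X_\sigma)=\phi(X_0)+o(1)$, since $N^{\gamma/a}=o(L_N)$. With the bounded quantity
$$\Sigma=N^{-1}\sum_x\eta^N(x)\phi(x)\,\hat{\mathbf P}_{\eta^N,x}\{\sigma<\infty\},$$
we conclude that
$$U_1=u_1\Sigma+o(1),\qquad U_2=u_2\Sigma+O(\varepsilon^{\alpha-\gamma'})+o(1). \tag{6.2}$$

*Step 2: eliminating the unknown constants.* Substitute (6.2) into (3.3). Since $L_N^a(1-\hat p(\xi/L_N))$ is bounded, this gives
$$u\,\Sigma=\langle\phi\bar b_\varepsilon\rangle_0^N+O(\varepsilon^{\alpha-\gamma'})+o(1),\qquad u:=u_2+\bar b_\varepsilon'(0)\big(1-\hat p(\xi/L_N)\big)v_Nu_1, \tag{6.3}$$
provided that $\xi=0$ or $v_N=O(L_N^a)$. Note that $u$ does not depend on $\eta^N$.

Let $\Sigma_0$ be the value of $\Sigma$ for $\lfloor N\rfloor\delta_0$. First take $\xi=0$ and $\varepsilon$ small. Then $u_1=1$ and $u\le\varepsilon^{\alpha-1}$, so (6.3) gives $\liminf\Sigma_0>0$. By (6.2), $\bar b(1)L_N^a/v_N=\Sigma_0+o(1)$. Hence $L_N^a\asymp v_N$, and (6.3) holds for all bounded $\xi$.

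Now write (6.3) for both $\eta^N$ and $\lfloor N\rfloor\delta_0$, and cross-multiply to eliminate $u$. Letting $\varepsilon\downarrow0$ gives
$$\Sigma\,\bar b(1)=\Sigma_0\,\langle\phi\bar b\rangle_0^N+o(1).$$
Multiplying by $u_1v_N/L_N^a$ proves (6.1).

Finally, for the initial state $\lfloor N\rfloor\delta_0$, we have
$$|1-\Theta_N(\xi)|\le\bar{\mathbf E}\Big[\ell\sup_{t\le\mathbf e}|1-\phi(X_t)|\Big]\Big/\bar{\mathbf E}\ell .$$
Here $\ell/L_N^a$ is uniformly integrable with mean tending to $\bar b(1)$, and $\sup_{t\le\mathbf e}|X_t|/L_N$ is tight. This proves the claim about $\Theta_N$. $\square$

We apply this result at the scale $M=N/\lambda$, for fixed $\lambda\ge1$. Set
$$c_N=\lambda^\alpha L_M^a/L_N^a,\qquad b^{(\lambda)}=\int_0^\infty\lambda e^{-\lambda u}b_u\,du=\lambda^{-\alpha}\bar b(\lambda\,\cdot).$$
The factor $c_N$ is bounded, since $v_N$ is increasing. Let $(\mathcal H_s)$ be the filtration of $(\eta_{Ns})$. For separated initial states,
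$$\mathbf E\Big[\int_s^\infty\lambda e^{-\lambda(u-s)}D^N(du,e_\xi)\,\Big|\,\mathcal H_s\Big]=c_N\,\Theta_M(\xi L_M/L_N)\,\langle\phi b^{(\lambda)}\rangle_s^N+o(1) \tag{6.4}$$
in $L^1(\mathbf P\otimes e^{-s}ds)$. Indeed, by Lemma 2.1(2) and (3.2), the states $\eta_{Ns}$ are separated and dust-free in probability under this measure. So (6.1) gives convergence in probability. By Proposition 5.6(1), both sides are at most $C(q+q^2)$, which upgrades this to $L^1$.

**Corollary 6.2.** *$L_N$ is regularly varying with index $\alpha/a$.*

*Proof.* Let $\eta_0=\lfloor N\rfloor\delta_0$ and $V_\lambda(\eta)=\mathbf E_\eta\int_0^\infty e^{-\lambda t}D^N(dt,1)$. The resolvent equation reads
$$V_1(\eta_0)=V_\lambda(\eta_0)+(\lambda-1)\,\mathbf E\int_0^\infty e^{-s}V_\lambda(\eta_{Ns})\,ds.$$
By (6.1), (6.4) and (3.3), it becomes
$$\bar b(1)=c_N\int_0^\infty e^{-\lambda u}\big(b_u(1)+(\lambda-1)\bar b_u(1)\big)du+o(1)=c_N\bar b(1)+o(1).$$
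So $c_N\to1$ for every $\lambda\ge1$. $\square$

### 6.2. Proofs of Theorems 1.6 and 1.5

*Proof of Theorem 1.6.* The initial states are separated, because $\hat\mu_0$ does not contain two piles at one location.

*Tightness.* For a bounded stopping time $\tau$, Proposition 5.6(1) and Corollary 6.2 give
$$\mathbf E\big[D^N_{\tau+1/\lambda}(1)-D_\tau^N(1)\,\big|\,\mathcal H_\tau\big]\le C\lambda^{-\alpha}q+o(1)\,q^{1+\gamma},$$
with $q$ evaluated at time $\tau$. By Aldous's criterion, $D^N(1)$ is tight with continuous limits. The case $\lambda=1$, together with $D_T^2=2\int_0^T(D_T-D_s)\,dD_s$ and the Cauchy–Schwarz inequality, bounds $D_T^N(1)$ in $L^2$.

The mass of particles whose lineage has moved farther than $RL_N$ is a submartingale. By the many-to-one formula and Proposition 5.6(3), its mean at time $T$ vanishes as $N\to\infty$ and then $R\to\infty$. So does the mean contribution of these particles to $D_T^N$. This gives compact containment. Corollary 3.2 now shows that $(\Xi^N,D^N)$ is tight with continuous limits.

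Let $(\Xi,D)$ be a subsequential limit. Since $L_N^a(1-\hat p(\xi/L_N))\to\psi(\xi)$, Corollary 3.2 gives (1.3) with $D$ in place of $\mathscr D$, and with the required covariations.

*Existence of the diversity.* Apply these identities to $f_\varepsilon=\int_\varepsilon^1b_u\,du$. We have $Bf_\varepsilon=b_1-b_\varepsilon$, and $f_\varepsilon'$ converges uniformly as $\varepsilon\downarrow0$. So every term except $\int_0^t\langle e_\xi b_\varepsilon\rangle_s\,ds$ converges locally uniformly in $L^1$, and therefore that term does too. Its limit $\mathscr D_t(e_\xi)$ is continuous, with variation at most $\mathscr D_t(1)$.

*Identification.* Let $r<t$, and let $\Phi$ be a bounded continuous functional of $(\Xi,D)$ up to time $r$. Integrate (6.4) over $s\in[r,t]$, multiply by $\Phi$ and pass to the limit. For a subsequential limit $\vartheta_\lambda$ of $\Theta_M(\xi L_M/L_N)$, we get
$$\mathbf E\Big[\Phi\int_r^t\!\!\int_s^\infty\lambda e^{-\lambda(u-s)}D(du,e_\xi)\,ds\Big]=\vartheta_\lambda\int_0^\infty e^{-u}\,\mathbf E\Big[\Phi\int_r^t\langle e_\xi b_{u/\lambda}\rangle_s\,ds\Big]du .$$
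Let $\lambda\to\infty$. By Proposition 6.1 and Corollary 6.2, $\vartheta_\lambda\to1$. By dominated convergence,
$$\mathbf E\big[\Phi\,(D_t-D_r)(e_\xi)\big]=\mathbf E\big[\Phi\,(\mathscr D_t-\mathscr D_r)(e_\xi)\big].$$
So $D(e_\xi)-\mathscr D(e_\xi)$ is a continuous martingale of finite variation, and it vanishes. Hence $\Xi$ is an $\mathtt{SP}(\alpha,\psi)$, and Proposition 4.1 gives convergence of the whole sequence. $\square$

*Proof of Theorem 1.5.* Uniqueness and the strong Markov property are Proposition 4.1.

For existence, choose $d'$ with $d+d'>a(1+1/\alpha)$. Choose a walk on $\mathbb Z^{d+d'}$ as in Theorem 1.6 whose limiting exponent is a positive multiple of $\psi(\xi)+|\xi'|^a$. For $a<2$, one can round a stable vector to the lattice and condition it to be nonzero. For $a=2$, one can match the covariance up to a scalar. Let $g(k)=(\alpha/\kappa)\mathbf 1\{k>0\}$.

Approximate $\mu_0\otimes\delta_0$ by one pile for each large atom and by many small piles for the remaining mass. Apply Theorem 1.6, project the limit onto $\mathbb R^d$, and dilate space to remove the constant in the exponent. This yields an $\mathtt{SP}(\alpha,\psi)$ from $\hat\mu_0$.

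As a limit of particle configurations, this process has the form required in Proposition 4.2. That proposition and Theorem 1.2 give (1). Property (2) follows from uniqueness, since $b_s(cz)=c^\alpha b_{s/c}(z)$ and $\psi(c^{\alpha/a}\xi)=c^\alpha\psi(\xi)$. Property (3) follows from (4.1) and (4.2). $\square$
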